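\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\BN}{\mathcal{BN}}
\newcommand{\cc}{\mathrm{c}}
\newcommand{\sv}{\mathrm{s}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Mukai's program for normalisations of singular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a K3 surface of genus $p$ with Picard group $\mathbb{Z}H$, and let $C$ be the normalisation of an arbitrary curve in $|H|$. We prove that $C$ determines $X$, together with the map $C\to X$, once its genus is at least a constant times $p^{2/3}$. If the genus is at least a constant times $p^{3/4}$ and the singularities are moderate, for example nodes, we reconstruct $X$ from a Brill--Noether locus of vector bundles on $C$. The exponent $3/4$ is optimal for this locus.
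\end{abstract}

\maketitle

\section{Introduction}

Let $(X,H)$ be a complex polarised K3 surface with $\Pic(X)=\mathbb{Z}H$ and genus $p$, so that $H^2=2p-2$. Feyzbakhsh \cite{Fey1,Fey2} proved that for $p\geq 11$, $p\neq 12$, every curve $D\in|H|$ determines $X$. The curve may be singular, but then its singular structure is part of the data. Our main result shows that for large $p$ this structure can be forgotten, even when almost all of the genus is lost with it.

\begin{Thm}\label{main.1}
There is an absolute constant $A$ with the following property. Let $(X,H)$ be as above, let $D\in|H|$ be any curve, and let $f\colon C\to X$ be its normalisation. Assume that the genus $g$ of $C$ satisfies
\[
g\geq A\,p^{2/3}.
\]
Let $(X',H')$ be a polarised K3 surface of genus at most $p$ with $\Pic(X')=\mathbb{Z}H'$, and let $f'\colon C\to X'$ be the normalisation of a curve in $|H'|$. Then there is an isomorphism $\varphi\colon X'\to X$ with $\varphi\circ f'=f$.
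\end{Thm}

Neither curve is assumed to be general, and their singularities are arbitrary.

We next describe the reconstruction. For a singular point $x\in D$, let $m_x$ be its multiplicity and $\delta_x$ its $\delta$-invariant. For $g\geq2$ put
\[
a=\lceil p/g\rceil,\qquad \tau=\max_x\,\delta_x/m_x,
\]
with $\tau=0$ if $D$ is smooth. A curve with only nodes and ordinary cusps has $\tau\leq 1/2$. Given $r\geq 2$, set $s=\lfloor p/r\rfloor$ and $v=(r,H,s)$. Let $M_X(v)$ be the moduli space of stable sheaves on $X$ with Mukai vector $v$. Let $\BN=M_C(r,2p-2,r+s)$ be the locus, with its reduced structure, of semistable vector bundles on $C$ of rank $r$ and degree $2p-2$ with $h^0\geq r+s$.

\begin{Thm}\label{main.2}
There is an absolute constant $A$ such that, whenever
\begin{equation}\label{range}
A\,a(a+\tau)\leq r\leq \sqrt{p}/10,
\end{equation}
the pull-back $E\mapsto f^*E$ is an isomorphism $\psi\colon M_X(v)\to\BN$. Every bundle in $\BN$ is stable and has $h^0=r+s$.
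\end{Thm}

If $g\geq 100A\,p^{3/4}$ and $\tau\leq p^{1/4}$, then \eqref{range} holds for $r=\lfloor\sqrt p/10\rfloor$.

\begin{Thm}\label{main.3}
Assume \eqref{range}.
\begin{itemize}
\item[(a)] Every $F\in\BN$ is globally generated, and the image of $C$ in the Grassmannian of rank $r$ quotients of $H^0(F)$ is isomorphic to $D$. Thus $X$ is obtained from any one bundle in $\BN$ by applying \cite{Fey1,Fey2} to this image.
\item[(b)] If $r$ divides $p-1$, then $\BN$ is itself a K3 surface and $X$ is a twisted Fourier--Mukai partner of it. Namely, if $\mathcal{E}$ is a twisted universal bundle on $C\times\BN$ and $y\in C$, then $X$ is the moduli space, for a generic polarisation, of twisted sheaves on $\BN$ with the Mukai vector of $\mathcal{E}|_{y\times\BN}$.
\end{itemize}
\end{Thm}

For ranks of order $\sqrt p$, the exponent $3/4$ cannot be lowered.

\begin{Thm}\label{main.4}
Let $p=rs+1$ with $r\geq2$ and $s\geq 100r$, and let $(X,H)$ be very general. For every $g$ with $2\leq g\leq\sqrt{2(r-1)p}$, there is a nodal curve $D\in|H|$ of geometric genus $g$ such that $\BN$ contains a bundle with $h^0\geq 2s$ which is not pulled back from $M_X(v)$. If $s=100r$, then $r=\lfloor\sqrt p/10\rfloor$ and this applies whenever $2\leq g\leq p^{3/4}/4$.
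\end{Thm}

We have not computed $A$, and our proofs require it to be large, so Theorems \ref{main.1}--\ref{main.3} say nothing for small $p$. We do not know whether the exponent $2/3$ is optimal, or whether ranks much smaller than $\sqrt p$ can be used below $p^{3/4}$.

\subsection{Previous work}
For smooth curves, generic uniqueness of the surface is due to Ciliberto, Lopez and Miranda \cite{CLM}. Mukai proposed the reconstruction through Brill--Noether loci and carried it out in genus $11$ \cite{Muk1,Muk2}. Arbarello, Bruno and Sernesi \cite{ABS} treated general curves with $p\equiv 3\pmod 4$, and Feyzbakhsh \cite{Fey1,Fey2} treated all curves in $|H|$. Her method was extended to moduli spaces of higher dimension in \cite{Fey3}, and to curves in $|mH|$ by Cheng, Li and Wu \cite{CLW}. All these results use vector bundles on the embedded curve $D$.

For normalisations of nodal curves, the map to $\mathcal{M}_g$ was studied by Flamini, Knutsen, Pacienza and Sernesi \cite{FKPS}. Kemeny \cite{Kem} and Ciliberto, Flamini, Galati and Knutsen \cite{CFGK} proved that it is generically finite on one component of the universal Severi variety when $g\geq15$. In its range, Theorem \ref{main.1} gives injectivity on the whole locus of surfaces of Picard rank one. A statement about all curves has to cope with normalisations that are far from Brill--Noether general: by Ciliberto and Knutsen \cite{CK}, their gonality can be as small as roughly $g^2/(4p)$. These curves are the source of Theorem \ref{main.4}.

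\subsection{The strategy of the proof}
Let $F$ be a bundle on $C$ generated by a space of sections $V$. Following Bayer \cite{Bay} and Feyzbakhsh \cite{Fey1}, we consider Harder--Narasimhan filtrations of $f_*F$ for Bridgeland stability conditions. Instead of locating the first wall, we compare these filtrations with those of $f_*\cO_C$. This shows that many of the relations among the sections extend to $X$. When $F$ comes from a second K3 surface, these relations cut out a correspondence of small degree, which turns out to contain the graph of an isomorphism. This gives Theorem \ref{main.1}.

For Theorem \ref{main.2} we also use the multiplication of $f_*\cO_C$. It implies that almost all relations extend, so that $F$ nearly descends to $D$. A parabolic Bogomolov inequality then gives a sheaf on $X$ with first Chern class $H$ which approximates $F$. A minimality argument shows that the best approximation is exact.

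\subsection*{Plan of the paper}
Section \ref{sec.2} collects results on stable sheaves and stability conditions. Section \ref{sec.3} extends relations from $C$ to $X$. Section \ref{sec.4} classifies the bundles in $\BN$, and Section \ref{sec.5} proves the four theorems.

\subsection*{Conventions}
We put $n=p-1$. The notations $x\lesssim y$ and $O(y)$ involve absolute constants which do not depend on $A$. The constant $A$ is chosen last, large compared with all of them.

\section{Stable sheaves and stability conditions on K3 surfaces}\label{sec.2}

\subsection{Mukai bundles}
Write $v(E)=(\rk E,\cc(E)H,\sv(E))$, where $\sv=\rk+\ch_2$. The slope is $\mu=\cc/\rk$ on $X$ and $\mu=\deg/\rk$ on $C$, and $\mu^{\pm}$ are the extreme Harder--Narasimhan (HN) slopes. On $X$, (semi)stable means torsion-free and slope (semi)stable. Tensor products of semistable sheaves are semistable modulo torsion \cite{HL}. For semistable $E$, Bogomolov's inequality and Mukai's inequality $v^2\geq-2$ for the stable factors give
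\begin{equation}\label{bog}
\ch_2(E)\leq n\,\mu(E)^2\rk E,\qquad\quad \rk(E)\,\sv(E)\leq p\,\cc(E)^2\ \text{ if }\cc(E)\neq0.
\end{equation}

A torsion-free sheaf with $\cc=-1$ is stable exactly when all its non-zero subsheaves have $\cc<0$. A saturated subsheaf $K\subset V\otimes\cO_X$ is locally free with $\cc(K)\leq0$. If $\cc(K)=0$, its Pl\"ucker coordinates are constant, so $K=V'\otimes\cO_X$ for a subspace $V'$. Consequently, if $\cc(K)=-1$, then $K$ is the direct sum of $H^0(K)\otimes\cO_X$ and a stable bundle.

For $1\leq q\leq\sqrt p/10$, put $s_q=\lfloor p/q\rfloor\geq100q$. The space $M_X(q,H,s_q)$ is non-empty, smooth and projective \cite[Chapter 10]{Huy}. Its points are stable sheaves, and they are locally free by \eqref{bog} applied to the double dual. We call them \emph{Mukai bundles of rank $q$}. The first lemma is a standard argument going back to Lazarsfeld \cite{Laz}.

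\begin{Lem}\label{mukai}
Let $T$ be a Mukai bundle of rank $q$. Then $h^0(T)=q+s_q$ and $h^1(T)=0$. The evaluation map is surjective with stable kernel, and it embeds $X$ in the Grassmannian. Any $q+1$ independent sections generate $T$ outside a finite set.
\end{Lem}

\begin{proof}
Let $U\subset H^0(T)$ have dimension $u>q$. The image of $U\otimes\cO_X\to T$ is globally generated and not trivial, so it has $\cc\geq1$. By stability, the cokernel has finite length $\ell$. The kernel has $\cc=-1$ and no sections, so it is stable, and \eqref{bog} gives
\[
(u-q)(u-s_q+\ell)\leq p<q(s_q+1).
\]
Riemann--Roch gives $h^0(T)=q+s_q+h^1(T)$. The inequality excludes $u=q+s_q+1$, and it forces $\ell=0$ when $u=q+s_q$. If the map to the Grassmannian were constant on a subscheme of length two, the sections vanishing there would have $u=s_q$ and $\ell\geq2q$. This is also excluded.
\end{proof}

\begin{Lem}\label{vanishing}
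Let $T$ be a Mukai bundle of rank $q$, and let $B$ be a semistable sheaf of rank $k$ such that either
\begin{itemize}
\item[(i)] $\cc(B)=0$ and $k\leq q$, or
\item[(ii)] $\cc(B)=-1$, $k\geq20q$ and $\sv(B)\geq-p/(4q)$.
\end{itemize}
If $H^1(B\otimes T)\neq0$, then $B$ has a torsion-free quotient $Q$ with $\cc(Q)=0$, $1\leq\rk Q\leq q$ and $-\ch_2(Q)>\frac{p}{2q^2}\rk Q$.
\end{Lem}

\begin{proof}
Serre duality gives a non-split extension $0\to T^\vee\to\tilde B\to B\to0$. We first find a subsheaf $B_1\subset\tilde B$ with $B_1\cap T^\vee=0$ such that $B_2=\tilde B/B_1$ is stable with $\cc=-1$.

In case (i), take the maximal subsheaf with $\cc=0$. It meets $T^\vee$ trivially, because its image in $B$ has $\cc\leq0$. In case (ii), $\rk(\tilde B)\,\sv(\tilde B)>4p$, so $\tilde B$ is not semistable. Its HN slopes are negative, so there are two HN factors $B_1,B_2$, both with $\cc=-1$, and $\rk B_1>k/2>q$. If $B_1\cap T^\vee\neq0$, the image of $B_1$ in $B$ has $\cc\geq0$ and hence vanishes, contradicting $\rk B_1>q$.

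Put $Q=B/B_1=B_2/T^\vee$ and $i=\rk Q$. Since $B_2$ is stable and $T^\vee$ is locally free, $Q$ is torsion-free. Since the extension does not split, $i\geq1$. By \eqref{bog} for $B_2$,
\[
-\sv(Q)\geq s_q-\frac{p}{q+i}>\frac{p\,i}{q(q+i)}-1.
\]
This gives the result provided $i\leq q$, which is clear in case (i). In case (ii) we have $-\sv(Q)=\sv(B_1)-\sv(B)\leq 2p/k+p/(4q)<p/(2q)-1$, so again $i\leq q$.
\end{proof}

Call $B$ \emph{$q$-regular} if every torsion-free quotient $Q$ with $\cc(Q)=0$ and $\rk Q\leq q$ satisfies $-\ch_2(Q)\leq\frac{p}{8q^2}\rk Q$. For a stable sheaf $B$ with $\cc(B)=-1$, put
\[
\epsilon(B)=p/\rk B-\sv(B)\geq0.
\]

\begin{Lem}\label{generation}
Let $T$ be a Mukai bundle of rank $q$.
\begin{itemize}
\item[(a)] If $B$ is semistable and $q$-regular with $\cc(B)=0$ and $\rk B\leq q$, then $B\otimes T$ is globally generated.
\item[(b)] Let $B$ be a stable bundle of rank $k\geq40q$ with $\cc(B)=-1$ and $k+\epsilon(B)\leq p/(4q)$. Then $B$ has a saturated subsheaf $B'$ of corank at most $16\epsilon(B)q^2/p$ such that $\cc(B')=-1$, $\sv(B')\geq\sv(B)$ and $B'\otimes T$ is globally generated.
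\end{itemize}
\end{Lem}

\begin{proof}
(a) Let $x\in X$. A torsion-free quotient of $\mathfrak m_xB$ with $\cc=0$ and rank $i\leq q$ has the form $\mathfrak m_xQ$, where $Q$ is such a quotient of $B$. The sheaf $Q$ is semistable, so $Q^{\vee\vee}/Q$ has length at most $-\ch_2(Q)$. Hence
\[
\dim Q/\mathfrak m_xQ=i+\dim\mathrm{Tor}_2(Q^{\vee\vee}/Q,\cO_x)\leq i-\ch_2(Q).
\]
It follows that $-\ch_2(\mathfrak m_xQ)\leq i-2\ch_2(Q)\leq p\,i/(2q^2)$. By Lemma \ref{vanishing}, $H^1(\mathfrak m_xB\otimes T)=0$ for every $x$.

(b) Put $t=p/(8q^2)>12$. Start with $B'=B$. While $B'$ is not $q$-regular, replace it by the kernel of a quotient violating the definition. As long as its corank $u$ is at most $k/2$, we have
\[
\sv(B)+(t-1)u\leq\sv(B')\leq\frac{p}{k-u}\leq\frac pk+\frac{tu}{100},
\]
so $u\leq2\epsilon(B)/t\leq4q$. Each step raises $u$ by at most $q$, so the process stops within this bound. The sheaves $\mathfrak m_xB'$ satisfy (ii), and the argument of (a) applies.
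\end{proof}

\begin{Lem}\label{base}
Let $T_1$ and $T$ be Mukai bundles of ranks $q_1$ and $q$, with $q_1\geq 50q$. For a non-zero subspace $U\subset H^0(T_1)$, the common zero scheme $Z$ of the sections in $U$ is finite, and the sequence
\[
U\otimes\Hom(T_1,T)\to H^0(T)\to H^0(T|_Z)\to0
\]
is exact.
\end{Lem}

\begin{proof}
A non-zero $u\in U$ gives a sequence $0\to S\to T_1^\vee\to I_u\to0$. By stability, the ideal $I_u$ has finite colength $z$ and $S$ is stable with $\cc(S)=-1$. Since $\sv(S)=s_{q_1}-1+z$, \eqref{bog} gives $z\leq2p/q_1^2+2\leq p/(4q^2)$. If $Q$ is a torsion-free quotient of $S$ with $\cc(Q)=0$ and rank $1\leq i\leq q$, then \eqref{bog} for its kernel gives
\[
-\ch_2(Q)\leq i+\frac{p}{q_1-1-i}-\sv(S)\leq 3i+\frac{4p\,i}{q_1^2}\leq\frac{p\,i}{2q^2}.
\]
So $H^1(S\otimes T)=0$ by Lemma \ref{vanishing}, and the image of $u\otimes\Hom(T_1,T)$ is $H^0(I_u\otimes T)$.

The same lemma gives $H^1(I\otimes T)=0$ for every ideal $I$ of colength at most $p/(2q^2)$. Applying this to $I_1\cap I_2$, we get $H^0(I_1\otimes T)+H^0(I_2\otimes T)=H^0((I_1+I_2)\otimes T)$ for ideals of colength at most $p/(4q^2)$. As the ideal of $Z$ is the sum of the $I_u$, the claim follows.
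\end{proof}

\subsection{Bridgeland stability conditions}
Fix a rational number $0<\nu<1$. Let $\cA\subset D^b(X)$ be the heart consisting of the complexes $E$ with cohomology in degrees $-1,0$ such that $\mu^+(\mathcal H^{-1}E)\leq-\nu<\mu^-(\mathcal H^0E)$. For $\gamma\in\{2,3\}$ and $0<t\leq n\nu^2/2$, put
\[
\cc^\nu=\cc+\nu\rk,\qquad\lambda=\lambda_{\gamma,t}=\ch_2+\gamma n\nu\,\cc+t\rk.
\]
Then $\lambda=\ch_2-(\gamma n\nu^2-t)\rk+\gamma n\nu\,\cc^\nu$ and $\gamma n\nu^2-t>n\nu^2$. So, up to a linear change of the central charge, $(\cA,-\lambda+\sqrt{-1}\,\cc^\nu)$ is one of the stability conditions of \cite[Sections 6--7]{Bri}.

An object of $\cA$ is \emph{positive} if all its non-zero quotients have $\lambda>0$. For $E\in\cA$, let $P(E)=P_{\gamma,t}(E)$ be the step of the HN filtration formed by the factors with $\lambda>0$. It is positive, and every map to $E$ from a positive object factors through it. It maximises $\lambda$ among the subobjects of $E$, and we write $\Lambda_{\gamma,t}(E)$ for the maximum. All subobjects of $E/P(E)$ have $\lambda\leq0$. If $E$ is a sheaf, then so is $P(E)$, and the sheaf kernel of $P(E)\to E$ is $\mathcal H^{-1}(E/P(E))$.

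Put $\phi(x)=nx^2+\gamma n\nu x+t$. This function is negative on $[-3\nu/2,-\nu/2]$, and a semistable sheaf $S$ satisfies $\lambda(S)\leq\phi(\mu(S))\rk S$. Applying this to the extreme slope HN factors gives
\begin{equation}\label{gap}
\mu^-(\mathcal H^0P)>-\nu/2\ \text{ for positive }P,\qquad \mu^+\big(\mathcal H^{-1}(E/P(E))\big)<-3\nu/2.
\end{equation}

\begin{Lem}\label{positive}
Let $B$ be semistable of slope $\mu\in[-\nu/2,0]$. If $n\mu^2\rk B-\ch_2(B)<\phi(\mu)/2$, then $B$ is positive. In particular, $\cO_X$ is positive.
\end{Lem}

\begin{proof}
Put $P=P(B)$, $Q=B/P$ and $\kappa=\phi(\mu)/(\mu+\nu)>0$. The sheaf $P$ is torsion-free with HN slopes in $(-\nu,\mu]$. On this interval $\phi(x)\leq\kappa(x+\nu)$ by convexity, so $\lambda(P)\leq\kappa\,\cc^\nu(P)$. By hypothesis $\lambda(B)>\kappa\,\cc^\nu(B)-\phi(\mu)/2$. Since $\lambda(Q)\leq0$, we get $\cc^\nu(Q)<\nu/2$. By \eqref{gap} this forces $\mathcal H^{-1}Q=0$. It also forces the quotient sheaf $\mathcal H^0Q$ of $B$ to have finite length. That length is $\lambda(Q)\leq0$, so $Q=0$.
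\end{proof}

\section{Extending relations among global sections}\label{sec.3}

In this section $f\colon C\to X$ is the normalisation of any curve $D\in|H|$ with $g\geq2$. Note that $D$ is integral. We take $\nu=1/(6a)$, so that $3n\nu\leq g-1$, and write $\cR=f_*\cO_C$.

\begin{Lem}\label{G}
The sheaf $G=P_{\gamma,t}(\cR)$ is semistable with $\cc(G)=0$ and $\rk G\leq1/\nu$, and it contains $\cO_X$.
\end{Lem}

\begin{proof}
The unit $\cO_X\to\cR$ factors through $G$, so the image of $G$ in $\cR$ has $\cc=1$. Let $N$ be the kernel and $w=\rk G$. If $w=0$, then $G$ is a subsheaf of $\cR$ and $\lambda(G)\leq1-g+3n\nu\leq0$, which is impossible. So $w>0$, and \eqref{gap} gives
\[
-\nu w/2<\cc(G)=\cc(N)+1<1-3\nu w/2.
\]
Hence $\nu w<1$ and $\cc(G)=0$. A non-zero torsion subsheaf of $G$ would embed in $\cR$ and have $\cc=1$. The quotient would then have slope $-1/w<-\nu$, contrary to \eqref{gap}. So $G$ is torsion-free. Every non-zero subsheaf meets $N$ in a sheaf with $\cc\leq-1$, and therefore has $\cc\leq0$.
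\end{proof}

Now let $V\otimes\cO_C\to F$ be a surjection onto a vector bundle of rank $\rho$ and degree $d$. Choose a subspace $V_0\subset V$ of dimension $\rho$ which generates $F$ generically, and put $\theta=d/(n\nu^2)=36a^2d/n$. If $G=P(\cR)$ and $P=P(f_*F)$, the composition $V\otimes G\to V\otimes\cR\to f_*F$ lifts to $P$.

\begin{Lem}\label{compare}
Every interval $I\subset(0,n\nu^2/2]$ of length at least $n\nu^2/3200$ contains a number $t$ such that $G=P_{2,t}(\cR)$ and $P=P_{2,t}(f_*F)$ have the following properties.
\begin{itemize}
\item[(a)] $\rk P\leq\rho\rk G+O(\theta)$, and the sheaf kernel of $V_0\otimes G\to P$ has rank $O(\theta)$.
\item[(b)] The sheaf kernel $\cN$ of $V\otimes G\to P$ satisfies $-\cc(\cN)\lesssim\nu\theta$.
\end{itemize}
\end{Lem}

\begin{proof}
The quotient of $f_*F$ by $V_0\otimes\cR$ has length $d$, and its subobjects in $\cA$ are its subsheaves. Therefore
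\begin{equation}\label{Lambda}
0\leq\Lambda_{\gamma,t}(f_*F)-\rho\,\Lambda_{\gamma,t}(\cR)\leq d.
\end{equation}
As a maximum of affine functions, $\Lambda_{2,t}(E)$ is convex in $t$, with derivative $\rk P_{2,t}(E)$ almost everywhere. Integrating over $I$, we find $t\in I$ with $\rk P-\rho\rk G\lesssim\theta$.

Lemma \ref{G} gives $\Lambda_{3,t}(\cR)=\Lambda_{2,t}(\cR)$, while $\Lambda_{3,t}(f_*F)\geq\Lambda_{2,t}(f_*F)+n\nu\,\cc(P)$. So \eqref{Lambda} gives $\cc(P)\leq\nu\theta$.

The map $V_0\otimes G\to P$ is injective in $\cA$. Its cokernel $Q$ is positive, and $\cc^\nu(Q)\lesssim\nu\theta$. The sheaf $\mathcal H^{-1}Q$ is the kernel in (a), and it lies in $V_0\otimes\ker(G\to\cR)$. By \eqref{gap}, both $\mathcal H^{-1}Q$ and $\mathcal H^0Q$ have rank $O(\theta)$. This proves (a). The cokernel of $V\otimes G\to P$ is a quotient of $\mathcal H^0Q$, so it has $\cc\geq-O(\nu\theta)$. Together with $\cc(P)\leq\nu\theta$, this gives (b).
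\end{proof}

A \emph{sheaf of relations} is a subsheaf of $V\otimes\cO_X$ which maps to zero in $f_*F$. Its reflexive hull is again a sheaf of relations, because $f_*F$ is pure.

\begin{Cor}\label{weak}
There is a sheaf of relations $K$ of corank $O(a\rho+a^2d/n)$ with $-\cc(K)\lesssim ad/n$.
\end{Cor}

\begin{proof}
Take $K=\cN\cap(V\otimes\cO_X)$. Its corank is at most $\rk P$. Subsheaves of $V\otimes(G/\cO_X)$ have $\cc\leq0$, so $\cc(K)\geq\cc(\cN)$.
\end{proof}

This suffices for Theorem \ref{main.1}. For Theorem \ref{main.2} the term $O(a\rho)$ must be replaced by $\rho$. The next proof uses a version of the holonomy group of Balaji and Koll\'ar \cite{BK}.

\begin{Lem}\label{domain}
Assume $p\geq Aa^4$. Let $G=P_{2,t}(\cR)$ with $t\leq n\nu^2/3200$, and let $G'=P_{2,t'}(\cR)$ with $t'\geq n\nu^2/4$. The multiplication of $\cR$ lifts to a map $G\otimes G\to G'$. The induced bilinear map $W\times W\to W'$ of fibres at the geometric generic point of $X$ has no zero divisors.
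\end{Lem}

\begin{proof}
Let $T$ be a Mukai bundle of rank $q=20/\nu$. Since $G$ is positive and $t\leq p/(8q^2)$, it is $q$-regular. Lemma \ref{generation} gives a sequence $0\to S\to(T^\vee)^{\oplus m}\to G\to0$.

The additive function $\cc+\rk/q$ is non-positive on subsheaves of $(T^\vee)^{\oplus m}$, and it equals $-\rk G/q\geq-1/2$ on $S$. So it is at least $-1/2$ on every quotient of $S$. As $\cc$ is an integer, $\mu^-(S)\geq-2/q$. The kernel of $(T^\vee\otimes T^\vee)^{\oplus m^2}\to G\otimes G$ thus has $\mu^-\geq-3/q>-\nu$, and this map is surjective in $\cA$.

For $T^\vee\otimes T^\vee$ we have $\mu=-\nu/10$ and $n\mu^2\rk-\ch_2\leq4q^2$. For the parameter $t'$ we have $\phi(\mu)\geq n\nu^2/20$. Since $p\geq Aa^4$, Lemma \ref{positive} shows that $T^\vee\otimes T^\vee$ is positive for $t'$. Hence so is $G\otimes G$, and the lift exists.

Semistable sheaves of slope zero, taken modulo sheaves of finite length, form a rigid abelian tensor category. The fibres at the generic points of $X$ and $D$ are fibre functors on it. By \cite[6.20]{Del}, the Tannakian subcategory generated by $G\oplus G'$ is the category of representations of a complex linear algebraic group $\Pi$. This group is connected: the algebra of functions on $\pi_0(\Pi)$ defines a connected finite \'etale cover of the complement of a finite set in $X$, and this complement is simply connected.

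Let $W_0,W_0'$ be the representations corresponding to $G,G'$. The tensor isomorphisms $\alpha$ from the forgetful functor to the fibre at the generic point of $D$ form a $\Pi$-torsor over $\mathbb C(C)$. Its coordinate ring $\Omega$ is a domain, because $\Pi$ is connected. The map $G\to\cR$ gives a linear form $\sigma$ on the fibre of $G$. We obtain a $\mathbb C$-linear equivariant map
\[
W_0\to\Omega,\qquad u\mapsto\big(\alpha\mapsto\sigma(\alpha u)\big),
\]
and similarly $W_0'\to\Omega$. These maps are compatible with products. The kernel of $W_0\to\Omega$ corresponds to a subsheaf of $\ker(G\to\cR)$ with $\cc=0$, so it vanishes by \eqref{gap}. Hence $W_0\times W_0\to W_0'$ has no zero divisors. This is the emptiness of a subvariety of $\mathbb P(W_0)\times\mathbb P(W_0)$, so it persists over every extension of $\mathbb C$. Any two fibre functors become isomorphic over an algebraically closed field, and the lemma follows.
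\end{proof}

\begin{Prop}\label{strong}
If $p\geq Aa^4$, there is a sheaf of relations $K$ of corank at most $\rho+O(a^2d/n)$ with $-\cc(K)\lesssim ad/n$.
\end{Prop}

\begin{proof}
Apply Lemma \ref{compare} to the intervals $(0,n\nu^2/3200]$ and $[n\nu^2/4,n\nu^2/2]$. We obtain $G,P,\cN$ and $G',P'$. Write $V=V_0\oplus V_1$ and $w=\rk G$, and put
\[
U=\cN\cap\big((V_0\otimes G)\oplus(V_1\otimes\cO_X)\big).
\]
Then $\rk U\geq\dim V_1-O(\theta)$ and $\cc(U)\geq\cc(\cN)$. Let $\cN^+$ and $U^+$ be the parts of the slope HN filtrations with slopes at least $-\nu$. All slopes of $\cN$ and $U$ are non-positive. So $\cN/\cN^+$ and $U/U^+$ have rank $O(\theta)$, and $\cc(U^+)\geq\cc(U)$.

Multiplication gives maps from $\cN^+$ and from $U^+\otimes G$ to $V\otimes G'$, and hence to $P'$. They become zero in $f_*F$. Since $\ker(P'\to f_*F)$ has slopes less than $-3\nu/2$, they are already zero in $P'$.

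Pass to the geometric generic point, and let $\pi\colon V\otimes W'\to P'$ be the resulting linear map. We regard $W$ as a subspace of $W'$ by multiplying with $1$. We have shown that
\[
\dim\pi(V\otimes W)\leq\rho w+O(\theta),\qquad\pi(U^+\cdot W)=0.
\]
Let $Y\subset V_0\otimes W$ be the sum of $V_0\otimes1$ and the projection of $U^+$. Then $\pi(Y\cdot W)\subset\pi(V\otimes W)$. The kernel of $\pi$ on $V_0\otimes W'$ has dimension $O(\theta)$, so
\[
\dim(Y\cdot W)\leq\rho w+O(\theta).
\]

Identify $V_0\otimes W$ with $W^\rho$. Let $Y_i\subset W$ consist of the $i$-th coordinates of those elements of $Y$ whose earlier coordinates vanish. Each $Y_i$ contains $1$. By Lemma \ref{domain} and Hopf's lemma on bilinear maps without zero divisors \cite[Chapter III]{ACGH}, $\dim(Y_i\cdot W)\geq\dim Y_i+w-1$. Summing gives $\dim(Y\cdot W)\geq\dim Y+\rho(w-1)$. Hence $\dim Y\leq\rho+O(\theta)$, that is, the map $U^+\to V_0\otimes(G/\cO_X)$ has rank $O(\theta)$. Its kernel $K$ is a sheaf of relations with $\rk K\geq\dim V_1-O(\theta)$ and $\cc(K)\geq\cc(U^+)$.
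\end{proof}

\section{The Brill--Noether loci}\label{sec.4}

Put $b=a(a+\tau)$. Throughout this section we assume \eqref{range}, that is, $Ab\leq r\leq\sqrt p/10$. In particular Proposition \ref{strong} applies.

\subsection{A parabolic Bogomolov inequality}
For a singular point $x\in D$, let $\kappa_x$ be the sum of the squared multiplicities of $D$ at $x$ and at the singular points infinitely near to $x$. Then $m_x^2\leq\kappa_x\leq4\delta_x$, so
\begin{equation}\label{kappa}
\textstyle\sum_x\kappa_x\leq4p,\qquad m_x\leq\kappa_x/m_x\leq4\tau.
\end{equation}
Let $B$ be a vector bundle on $X$, and let $f^*B\to F$ be a surjection onto a vector bundle of rank $\rho$ and degree $d$. Write $\rho+j_x$ for the minimal number of generators at $x$ of the image of $B\to f_*F$. The number
\[
J(B,F)=\frac1{2n}\sum_x\kappa_xj_x
\]
measures how far this quotient is from descending to a vector bundle on $D$.

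\begin{Lem}\label{J}
Let $T$ be $\cO_X$ or a Mukai bundle. If $B\otimes T$ is globally generated, then $J(B,F)\lesssim b\,\big(d/n+\rho\,\mu(T)\big)$.
\end{Lem}

\begin{proof}
Tensoring with $T$ multiplies $J$ by $\rk T$, and $J$ depends only on the image of $B$. So we may assume $T=\cO_X$ and $B=V\otimes\cO_X$. Take a locally free $K$ as in Proposition \ref{strong}. A non-zero maximal minor of $K\to V\otimes\cO_X$ has divisor $kD+\Gamma\in|cH|$, where $D\not\subset\Gamma$ and $c\lesssim ad/n$. The drop in rank of this map at $x$ is at most the multiplicity of the divisor. Thus
\[
j_x\lesssim a^2d/n+c\,m_x+\operatorname{mult}_x\Gamma.
\]
Now use \eqref{kappa} and $\sum_xm_x\operatorname{mult}_x\Gamma\leq D\cdot\Gamma\leq2nc$.
\end{proof}

For a saturated subsheaf $S\subset B$, let $\rho(S)$ be the rank of $f^*S\to F$. The next statement is a Bogomolov inequality for a parabolic structure along $D$. We prove it by the usual passage to a ramified cover, as in \cite{Bis}.

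\begin{Prop}\label{parabolic}
Let $m$ be a positive integer, and put $\beta=1/m$ and $\cc_\beta(S)=\cc(S)-\beta\rho(S)$. There is a filtration $0=S_0\subset S_1\subset\dots\subset B$ by saturated subsheaves, with factors of ranks $r_l$, such that the numbers $\mu_l=(\cc_\beta(S_l)-\cc_\beta(S_{l-1}))/r_l$ decrease and
\[
\ch_2(B)-\beta d+\beta^2n\big(\rho-J(B,F)\big)\leq n\sum_lr_l\mu_l^2.
\]
\end{Prop}

\begin{proof}
Blow up singular points until the strict transform of $D$ is $C$. The total transform is $C+\sum_x\Theta_x$, where $\Theta_x$ lies over $x$. We have $\Theta_x\cdot C=-\Theta_x^2=\kappa_x$ and $C^2+\sum_x\kappa_x=2n$.

Adjoin $m$-th roots of local equations of these divisors and resolve equivariantly. This gives a smooth projective surface $\pi\colon Y\to X$, generically Galois, on which the pull-backs of $C$ and $\Theta_x$ are $m$ times effective divisors $C'$ and $\Theta_x'$. All intersection numbers on $Y$ will be divided by $\deg\pi$.

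Let $\cB_1$ be the kernel of the surjection from $\pi^*B$ to the pull-back of $F$ to $C'$. It is locally free, and
\[
\ch_2(\cB_1)=\ch_2(B)-\beta d+\rho\beta^2C^2/2.
\]
Near a singular point $x$, choose a splitting $B=K_x\oplus B_x$ into free sheaves, where $K_x$ maps to zero in $f_*F$ and $\rk B_x=\rho+j_x$. Near $\pi^{-1}(x)$ we get $\cB_1=\pi^*K_x\oplus\cB_x$ with $\det\cB_x=\cO(-\rho C')$. Replacing $\cB_x$ by $\cB_x(-\Theta'_x)$ changes $\ch_2$ by
\[
\rho\,C'\cdot\Theta_x'+(\rho+j_x)(\Theta_x')^2/2=\beta^2\kappa_x(\rho-j_x)/2.
\]
Doing so for every $x$ gives a bundle $\cB$ whose $\ch_2$ is the left side of the required inequality.

Take the HN filtration of $\cB$ for the nef and big class $\pi^*H$. It is Galois invariant, so generically it comes from a filtration of $B$ by saturated subsheaves $S_l$. Curves contracted by $\pi$ do not contribute to degrees, so the step corresponding to $S_l$ has degree $2n\,\cc_\beta(S_l)$. By Bogomolov's theorem \cite[Theorem 7.3.3]{HL} and the Hodge index theorem, the $l$-th factor has $\ch_2\leq nr_l\mu_l^2$.
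\end{proof}

\subsection{Approximation by sheaves on the surface}
Consider an exact sequence of bundles $0\to M\to V\otimes\cO_C\to F\to0$, with $\rk F=\rho$ and $\deg F=d$. For a saturated $K\subset V\otimes\cO_X$, let $K^\perp\subset V^*\otimes\cO_X$ be its annihilator, and let $\rho(K^\perp)$ be the rank of $f^*K^\perp\to M^\vee$. Define
\begin{equation}\label{dist}
\dist(K)=\rho(K)+\rho(K^\perp)=2\rho(K)+\rk M-\rk K.
\end{equation}
This number vanishes exactly when $f^*K$ and $M$ agree generically. It is unchanged if we dualise the sequence and replace $K$ by $K^\perp$.

\begin{Prop}\label{approx}
There is a saturated $K\subset V\otimes\cO_X$ with $-\cc(K)\leq3d/(4n)$ and $\dist(K)\lesssim bd/n$.
\end{Prop}

\begin{proof}
By Lemma \ref{J}, we can choose $m\lesssim b$ so that $\beta J(V\otimes\cO_X,F)\leq d/(8n)$. Apply Proposition \ref{parabolic} and put $x_l=-\mu_l$. Subsheaves of $V\otimes\cO_X$ have $\cc\leq0$, so $0\leq x_l\leq\beta$. Since $\sum r_lx_l=\beta\rho$, the inequality reads
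\[
\sigma:=\sum_lr_l\,x_l(\beta-x_l)/\beta\leq\frac{9d}{8n}.
\]
For any step $K=S_i$ we have
\[
\sum_{l\leq i}r_lx_l=-\cc(K)+\beta\rho(K),\qquad\sum_{l>i}r_l(\beta-x_l)=-\cc(K)+\beta\rho(K^\perp).
\]
Let $K^-$ and $K^+$ be the steps formed by the factors with $x_l\leq\beta/4$ and $x_l\leq3\beta/4$ respectively. These identities give $\beta\dist(K^\pm)\leq4\sigma$ and $-\cc(K^-)-\cc(K^+)\leq4\sigma/3$. So one of $K^\pm$ works.
\end{proof}

\begin{Cor}\label{small}
A vector bundle $F$ on $C$ with $\mu^+(F)\leq2n/r$ and $\rk F\leq r/2$ satisfies $h^0(F)\leq3\rk F$.
\end{Cor}

\begin{proof}
Replace $F$ by a globally generated subsheaf for which $\eta=h^0/\rk$ is maximal among all non-zero subsheaves. Let $\rho$ be its rank and $V=H^0(F)$. Its degree is at most $2n\rho/r\leq n$. Proposition \ref{approx} therefore gives $K=V'\otimes\cO_X$ with $\dist(K)\lesssim\rho/A$, so $\dist(K)\leq\rho/2$. Then $\dim V'\geq\eta\rho-3\rho/2$, and $V'$ generates a subsheaf of rank at most $\rho/2$. Maximality gives $\eta-3/2\leq\eta/2$.
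\end{proof}

\subsection{The maximum number of global sections}
We allow ranks smaller than $r$, because this will also give the stability of $f^*E$.

\begin{Prop}\label{classify}
Let $F$ be a vector bundle on $C$ of rank $r-h$, where $0\leq h<r$, with $\mu^+(F)\leq2n/r$. Let $V\subset H^0(F)$ be a subspace with
\[
r+s-2h\leq\dim V\leq r+s+1.
\]
Then $h=0$, $\dim V=r+s$ and $F\cong f^*E$ for some $E\in M_X(v)$.
\end{Prop}

\begin{proof}
\emph{Step 1: a symmetric situation.} Let $M_0$ be the kernel of $V\otimes\cO_C\to F$, and let $M$ be the part of its HN filtration with slopes at least $-2n/r$. Put $F'=(V\otimes\cO_C)/M$. Any subsheaf of $F'$ is an extension of a subsheaf of $F$, of some rank $r_1$, by a subsheaf of $M_0/M$, of some rank $r_2$. Its degree is at most $2n(r_1-r_2)/r$. In particular
\[
\mu^+(F')\leq2n/r,\qquad\mu^+(M^\vee)\leq2n/r.
\]
Write $\deg F'=2n(1-e/r)$ with $e\in\mathbb Q$. As $F'$ is globally generated, $F'=F_0\oplus\cO_C^{\oplus u}$ with $u=h^0(F'^\vee)$. The degree bound for $F'$ and for $F_0$ gives
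\begin{equation}\label{e}
h\leq e\leq r,\qquad r-e\leq\rk F'-u\leq\rk F'\leq r+e.
\end{equation}

\emph{Step 2: the best approximation.} Apply Proposition \ref{approx} to $F'$. We get $K$ with $\cc(K)\geq-1$ and $\dist(K)\lesssim r/A$. If $\cc(K)=0$, then at least $s-4r$ independent sections generate a subsheaf of $F'$ of rank $O(r/A)$, contrary to Corollary \ref{small}. So $\cc(K)=-1$. The bound on $\cc(K)$ then gives $e\leq r/3$.

Among all saturated $K\subset V\otimes\cO_X$ with $\cc(K)=-1$, choose one for which $j=\dist(K)$ is minimal. Thus $j\lesssim r/A$. Put $\Delta=j+e+1\leq r$. Let $F_1\subset F'$ and $F_2\subset M^\vee$ be the images of $f^*K$ and $f^*K^\perp$. Their ranks add up to $j$.

Write $K=K_1\oplus\cO_X^{\oplus i_1}$ and $K^\perp=K_2\oplus\cO_X^{\oplus i_2}$, with $K_1,K_2$ stable of ranks $k_1,k_2$. The map $V\to H^0(F')$ is injective, and $V^*\to H^0(M^\vee)$ has a kernel of dimension $u$. So Corollary \ref{small} for $F_1$ and $F_2$ gives $i_1\leq3j$ and $i_2\leq u+3j$. With \eqref{e} we obtain
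\[
k_1\geq s-3e-4j,\qquad k_2\geq r-e-4j.
\]
In particular, both ranks are at least $r/2$. Let $E=(V\otimes\cO_X)/K$, so that $K^\perp=E^\vee$, and let $\ell$ be the length of $E^{\vee\vee}/E$. Then $\ch_2(K_1)+\ch_2(K_2)=\ell$, and hence
\begin{equation}\label{eps}
\epsilon(K_1)+\epsilon(K_2)+\ell=(p-k_1k_2)\Big(\frac1{k_1}+\frac1{k_2}\Big)\lesssim\frac{\Delta p}{r^2}.
\end{equation}

It follows that $k_i+\epsilon(K_i)\lesssim p/r$. So there is an absolute constant $c_0>0$ such that Lemma \ref{generation}(b) applies to $K_1$ and $K_2$ for all $1\leq q\leq c_0r$. Add back the trivial summands. For $B=K$ or $K^\perp$ and a Mukai bundle $T$ of rank $q$, we get a saturated $B_q\subset B$ such that
\begin{equation}\label{Bq}
\cc(B_q)=-1,\qquad\rk(B/B_q)\lesssim\Delta q^2/r^2,\qquad-\ch_2(B_q)\lesssim p/r,
\end{equation}
and $B_q\otimes T$ is globally generated. The stable summand of $B_q$ has rank at least $r/4$.

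\emph{Step 3: a bound for $e$.} Every non-zero locally free quotient of $f^*B_q$ has slope at least $-2n/q$. So at most $\rk(B/B_q)$ of the HN slopes of the corresponding $F_i$, counted with multiplicity, are less than $-2n/q$. For $1\leq l\leq\rk F_i$, take $q=\lfloor c_1r\sqrt{l/\Delta}\rfloor\geq1$, where the absolute constant $c_1\leq c_0$ is so small that $\rk(B/B_q)<l$. Then the $l$-th lowest slope of $F_i$ is at least $-O(n/r)\sqrt{\Delta/l}$. Summing over $l$ gives
\[
\deg F_1+\deg F_2\geq-O(n/r)\sqrt{j\Delta}.
\]

For an upper bound, let $\bar K$ be the saturation of $f^*K$ in $V\otimes\cO_C$. The quotient $(V\otimes\cO_C)/\bar K$ is the image of $f^*E\to f^*(E^{\vee\vee})$. By \eqref{kappa}, this image has colength $O(b\ell)$, so $\deg\bar K\leq-2n+O(b\ell)$. The sheaves $F_1$ and $F_2$ are subsheaves of full rank in $\bar K/(\bar K\cap M)$ and in the dual of $M/(\bar K\cap M)$. By \eqref{eps},
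\[
\deg F_1+\deg F_2\leq\deg\bar K-\deg M\leq-2ne/r+O(n/r)\,\Delta/A.
\]
Comparing the two bounds gives $e\lesssim\sqrt{j\Delta}+\Delta/A$. Hence $\Delta\lesssim j$ if $j\geq1$, and $e<1$ if $j=0$.

\emph{Step 4: $j=0$.} Suppose $j\geq1$, and choose $B\in\{K,K^\perp\}$ with $\rho(B)\geq j/2$. Take $q=\lfloor c_2r\rfloor$, where the absolute constant $c_2\leq c_0$ is so small that $\rk(B/B_q)\leq j/10$. Let $F_3$ be the image of $f^*B_q$ in $F'$ or $M^\vee$, and let $\rho$ be its rank. Then $2j/5\leq\rho\leq j$ and $\deg F_3\leq2n\rho/r$. Lemma \ref{J} gives $J(B_q,F_3)\lesssim\rho/A$.

Apply Proposition \ref{parabolic} to $f^*B_q\to F_3$ with $\beta=1/(2\rho)$. All $\mu_l$ are non-positive, and $\sum r_l|\mu_l|=3/2$. So $\cc_\beta(S_l)$ is non-increasing from $0$ to $-3/2$, and it lies between $\cc(S_l)-1/2$ and $\cc(S_l)$. Hence there is an index $l_0$ with $\cc(S_l)=0$ for $l<l_0$ and $\cc(S_l)=-1$ for $l\geq l_0$. The sheaf $S_{l_0-1}$ lies in the trivial summand, so its corank is at least $r/4$. Therefore $|\mu_l|\leq6/r$ for $l\leq l_0$, and $\sum_{l\leq l_0}r_l\mu_l^2\leq9/r$.

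For $l>l_0$ put $\rho_l=\rho(S_l)-\rho(S_{l-1})$ and $y_l=\rho_l/r_l\in[0,1]$. Then $\mu_l=-\beta y_l$, so the $y_l$ increase. Divide the inequality of Proposition \ref{parabolic} by $n\beta^2$ and use \eqref{Bq}. We get
\[
\sum_{l>l_0}\rho_ly_l\geq\rho-O(\rho/A)-O(\rho^2/r)\geq\tfrac34\rho.
\]
Let $S$ be the step obtained by discarding the factors with $l>l_0$ and $y_l>1/2$. Then $\cc(S)=-1$, and \eqref{dist} gives
\[
\dist(B_q)-\dist(S)=\sum_{y_l>1/2}r_l(2y_l-1)\geq\sum_{l>l_0}\rho_l(2y_l-1)\geq\frac\rho2\geq\frac j5.
\]
Since $\dist(B_q)\leq j+j/10$, we have $\dist(S)<j$. So $S$ or $S^\perp$ contradicts the minimality of $j$.

\emph{Step 5: conclusion.} Now $j=0$ and $e<1$. By \eqref{e}, $h=u=0$ and $\rk F'=r$. The degree bound of Step 1 shows that $F'\to F$ is injective. Also $i_1=i_2=0$, so $K$ and $E$ are stable, of ranks $k_1=\dim V-r\geq s$ and $r$. By \eqref{eps}, $k_1r\leq p$, so $k_1=s$. Inequality \eqref{bog} gives $\sv(K)\leq r$ and $\sv(E)\leq s$. These two numbers add up to $r+s$, so $E\in M_X(v)$. Finally, $j=0$ means $f^*K=M$. Thus $f^*E=F'\subset F$, and equality holds because $\deg F\leq2n$.
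\end{proof}

\section{The final results}\label{sec.5}

\begin{proof}[Proof of Theorem \ref{main.1}]
We have $a\leq2p^{1/3}/A$. Put $q=\lceil\sqrt A\rceil a$, let $T_1$ be a Mukai bundle of rank $100q$ on $X$, and put $V=H^0(T_1)$. For sheaves on $X'$, the invariants $\cc$ and $\mu$ refer to $H'$.

Apply Corollary \ref{weak} on $X'$ to the bundle $f^*T_1$, which has degree $2n$. Since $X'$ has genus at most $p$, we get a sheaf of relations $K\subset V\otimes\cO_{X'}$ of corank $O(aq)$ with $-\cc(K)\lesssim a$. We have $\dim V\geq p/(100q)$ and $aq^2\lesssim p/A^2$, so $\rk K\geq\frac12\dim V$. Let $K_0$ be the reflexive hull of the first HN factor of $K$. It is a semistable bundle of relations with $0\leq-\mu(K_0)\lesssim aq/p$. In particular $\mu(K_0)>-1$, so $K_0\to V\otimes\cO_{X'}$ vanishes at only finitely many points. Let $X^\circ\subset X'$ be their complement.

Let $Y\subset X^\circ\times X$ be the zero scheme of the composition $K_0\to V\otimes\cO\to T_1$, and let $\pi\colon Y\to X^\circ$ be the projection. Then $Y$ contains the generic point of the curve $(f',f)(C)$, and $\pi$ is finite by Lemma \ref{base}. Let $T$ be a Mukai bundle of rank $q$ or $2q$ on $X$. By the same lemma, the complex
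\[
K_0\otimes\Hom(T_1,T)\to H^0(T)\otimes\cO_{X^\circ}\to\pi_*(T|_Y)\to0
\]
is exact on every fibre. So $\pi_*(T|_Y)$ is globally generated, and it is the quotient of the cokernel of the first map by a torsion sheaf. The image of the first map has slope at least $\mu(K_0)$. Therefore
\begin{equation}\label{cY}
\cc\big(\pi_*(T|_Y)\big)\leq-h^0(T)\,\mu(K_0)\lesssim a.
\end{equation}

For a closed subscheme $Z\subset Y$, let $[Z]$ be its two-dimensional cycle. Define $l(Z)$ by $\pi_*(H\cdot[Z])=l(Z)H'$, so that $0\leq l(Z)\leq l(Y)$. The sheaf $\pi_*(T|_Z)$ is globally generated, so
\begin{equation}\label{cZ}
0\leq\cc\big(\pi_*(T|_Z)\big)=\rk(T)\,\cc(\pi_*\cO_Z)+l(Z).
\end{equation}
Take $Z=Y$, and use \eqref{cY} for rank $q$ and \eqref{cZ} for rank $2q$. This gives $l(Y)\lesssim a$. Since $q\geq\sqrt A\,a$, integrality in \eqref{cY} and \eqref{cZ} now gives
\[
\cc(\pi_*\cO_Y)=0,\qquad\cc(\pi_*\cO_Z)\geq0\ \text{ for every closed }Z\subset Y.
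\]

It follows that the push-forward of the largest ideal of $\cO_Y$ supported in dimension at most one has $\cc\leq0$. So this ideal has finite length, and the curve $(f',f)(C)$ lies generically on a two-dimensional irreducible component $Z$ of $Y$. Give $Z$ its reduced structure. The discriminant of $\pi_*\cO_Z$ is a non-zero section of $\cO(-2\,\cc(\pi_*\cO_Z)H')$, so it is a non-zero constant. Thus $Z\to X^\circ$ is \'etale outside a finite set. By simple connectedness it is an isomorphism there. So $Z$ defines a rational map $\varphi\colon X'\dashrightarrow X$ with $\varphi\circ f'=f$ and $\varphi^*H=lH'$, where $1\leq l\lesssim a$.

Suppose $\varphi$ is not a morphism, and resolve it by a minimal sequence of blow-ups. The pull-back of $H$ is a nef class $lH'-\sum k_iE_i$, where the $E_i$ are the total exceptional divisors. So $\sum k_i^2\leq l^2H'^2\leq2nl^2$. The last exceptional curve is not contracted, and every curve on $X$ has degree at least $2n$. So some $k_i\geq2n$, and $l^2\geq2n$. This contradicts $l\lesssim p^{1/3}/A$.

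Hence $\varphi$ is a morphism. It is finite because $\varphi^*H$ is ample, and \'etale because both canonical bundles are trivial. As $X$ is simply connected, $\varphi$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main.2}]
Let $E\in M_X(v)$, put $V=H^0(E)$, and let $K$ be the kernel of the evaluation map. By stability and Lemma \ref{mukai},
\begin{equation}\label{hom}
H^0(E(-H))=0,\qquad\Hom(K,E(-H))=0.
\end{equation}
So $V$ injects into $H^0(f^*E)$.

Suppose $f^*E$ is not stable. Then it has a stable quotient $Q$ of rank $r-h$, with $1\leq h<r$, and slope at most $2n/r$. The kernel of $V\to H^0(Q)$ has dimension at most $h+1$. Otherwise we could complete $h+2$ independent elements of it to $r+1$ independent sections generating a subsheaf of $f^*E$ of rank less than $r$, contrary to Lemma \ref{mukai}. So the image of $V$ has dimension at least $r+s-2h$, which contradicts Proposition \ref{classify}. Hence $f^*E$ is stable and $\psi$ is a morphism to $\BN$. Proposition \ref{classify} with $h=0$ shows that $\psi$ is surjective and that $H^0(f^*E)=V$.

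An isomorphism $f^*E\cong f^*E'$ identifies $V$ with $H^0(E')$. The resulting map $K\to E'$ vanishes on $D$, so it is zero by stability, as in \eqref{hom}. Hence $E\cong E'$, and $\psi$ is injective.

Since $H^1(E)=0$, any class in $\Ext^1(E,E)$ is induced by a map $\sigma\colon K\to E$. If its pull-back to $C$ vanishes, then $f^*\sigma$ extends to a map $V\otimes\cO_C\to f^*E$. This extension lifts to $X$, because $H^0(f^*E)=V$. After subtracting the lift, $\sigma$ vanishes on $D$, so it is zero by \eqref{hom}. Thus $d\psi$ is injective. As $M_X(v)$ is smooth and projective, $\psi$ is an isomorphism onto $\BN$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main.3}]
By Theorem \ref{main.2}, $F=f^*E$ and $H^0(F)=H^0(E)$. So the map from $C$ to the Grassmannian is $f$ followed by the embedding of Lemma \ref{mukai}. This proves (a).

If $r$ divides $p-1$, then $rs=p-1$ and $v^2=0$, so $M_X(v)$ is a K3 surface. The surface $X$ is the moduli space of twisted sheaves on $M_X(v)$ whose Mukai vector is that of a fibre of the twisted universal bundle; see \cite[proof of Theorem 1.3]{Fey1}. By Theorem \ref{main.2}, the pull-back of this bundle under $f\times\psi^{-1}$ is a twisted universal bundle on $C\times\BN$. This proves (b).
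\end{proof}

\begin{proof}[Proof of Theorem \ref{main.4}]
By \cite[Theorem 0.1]{CK}, on a general polarised K3 surface of genus $p$ there is a nodal curve in $|H|$ of geometric genus $g$ whose normalisation has a $g^1_r$ if and only if
\[
p-g\geq\alpha\big(g-(r-1)(\alpha+1)\big),\qquad\text{where }\alpha=\Big\lfloor\frac{g}{2(r-1)}\Big\rfloor.
\]
In our range the right side is at most $g^2/(4(r-1))\leq p/2$, and $g\leq p/2$. So such a curve exists. Let $L$ be a line bundle of degree $r$ on its normalisation with $h^0(L)\geq2$, and put $i=\lceil2s/r\rceil-1$. Choose an effective divisor $Z$ of degree $2s-ir\geq1$, and put
\[
F=\big(L^{\otimes i}(Z)\big)^{\oplus r}.
\]
This bundle is semistable of rank $r$ and degree $2p-2$, and $h^0(F)\geq r(i+1)\geq2s$. Its determinant varies with $Z$. For general $Z$ it differs from $f^*H$, so $F$ is not pulled back from $M_X(v)$.
\end{proof}

\begin{thebibliography}{CFGK}

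\bibitem[ABS]{ABS} E.~Arbarello, A.~Bruno and E.~Sernesi, \emph{Mukai's program for curves on a K3 surface}, Algebr. Geom. 1 (2014).

\bibitem[ACGH]{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths and J.~Harris, \emph{Geometry of algebraic curves, Vol.~I}, Springer, 1985.

\bibitem[BK]{BK} V.~Balaji and J.~Koll\'ar, \emph{Holonomy groups of stable vector bundles}, Publ. Res. Inst. Math. Sci. 44 (2008).

\bibitem[Bay]{Bay} A.~Bayer, \emph{Wall-crossing implies Brill--Noether: applications of stability conditions on surfaces}, in Algebraic geometry: Salt Lake City 2015, Amer. Math. Soc., 2018.

\bibitem[Bis]{Bis} I.~Biswas, \emph{Parabolic bundles as orbifold bundles}, Duke Math. J. 88 (1997).

\bibitem[Bri]{Bri} T.~Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).

\bibitem[CLW]{CLW} Y.~Cheng, Z.~Li and H.~Wu, \emph{Mukai's program for non-primitive curves on K3 surfaces}, arXiv:2208.07226.

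\bibitem[CFGK]{CFGK} C.~Ciliberto, F.~Flamini, C.~Galati and A.~L.~Knutsen, \emph{Moduli of nodal curves on K3 surfaces}, Adv. Math. 309 (2017).

\bibitem[CK]{CK} C.~Ciliberto and A.~L.~Knutsen, \emph{On $k$-gonal loci in Severi varieties on general K3 surfaces and rational curves on hyperk\"ahler manifolds}, J. Math. Pures Appl. 101 (2014).

\bibitem[CLM]{CLM} C.~Ciliberto, A.~Lopez and R.~Miranda, \emph{Projective degenerations of K3 surfaces, Gaussian maps, and Fano threefolds}, Invent. Math. 114 (1993).

\bibitem[Del]{Del} P.~Deligne, \emph{Cat\'egories tannakiennes}, in The Grothendieck Festschrift, Vol.~II, Birkh\"auser, 1990.

\bibitem[Fey1]{Fey1} S.~Feyzbakhsh, \emph{Mukai's program (reconstructing a K3 surface from a curve) via wall-crossing}, J. Reine Angew. Math. 765 (2020); corrected version, arXiv:1710.06692.

\bibitem[Fey2]{Fey2} S.~Feyzbakhsh, \emph{Mukai's program (reconstructing a K3 surface from a curve) via wall-crossing, II}, arXiv:2006.08410.

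\bibitem[Fey3]{Fey3} S.~Feyzbakhsh, \emph{Hyperk\"ahler varieties as Brill--Noether loci on curves}, arXiv:2205.00681.

\bibitem[FKPS]{FKPS} F.~Flamini, A.~L.~Knutsen, G.~Pacienza and E.~Sernesi, \emph{Nodal curves with general moduli on K3 surfaces}, Comm. Algebra 36 (2008).

\bibitem[Huy]{Huy} D.~Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem[HL]{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem[Kem]{Kem} M.~Kemeny, \emph{The moduli of singular curves on K3 surfaces}, J. Math. Pures Appl. 104 (2015).

\bibitem[Laz]{Laz} R.~Lazarsfeld, \emph{Brill--Noether--Petri without degenerations}, J. Differential Geom. 23 (1986).

\bibitem[Muk1]{Muk1} S.~Mukai, \emph{Curves and K3 surfaces of genus eleven}, in Moduli of vector bundles (Sanda, 1994; Kyoto, 1994), Dekker, 1996.

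\bibitem[Muk2]{Muk2} S.~Mukai, \emph{Non-abelian Brill--Noether theory and Fano 3-folds}, Sugaku Expositions 14 (2001).

\end{thebibliography}

\end{document}
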